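\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amsmath,amssymb,mathtools,bbm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbf T}
\newcommand{\1}{\mathbbm 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Leb}{Leb}
\renewcommand{\le}{\leqslant}
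\renewcommand{\ge}{\geqslant}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}
\newlist{longlist}{enumerate}{1}
\setlist[longlist]{label=\textup{(\roman*)},leftmargin=*,nosep}

\begin{document}

\title[Quenched Lifshits tail on Bienaym\'e--Galton--Watson trees]
{Quenched Lifshits tail of the absolutely continuous spectrum on the
local limit of sparse \ER{} random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the graph Laplacian on the Bienaym\'e--Galton--Watson tree with
Poissonian offspring of arbitrary mean $\lambda>1$, the local limit of
supercritical \ER{} graphs. Its averaged spectral measure is known to have a
Lifshits tail with exponent $1/2$. We determine the absolutely continuous part
of the spectral measure of the individual infinite tree in this tail. Outside a
negligible set of energies, its density equals
$\exp[-(\kappa_\lambda\fh_\lambda+o(1))E^{-3/2}]$ as $E\downarrow0$. The
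quenched Lifshits exponent is therefore $3/2$, while the mean of the same
density has exponent $1/2$. Both constants are identified: $\kappa_\lambda$ is
the cost of an optimal trap, and $\fh_\lambda$ is an entropy of harmonic measure.
\end{abstract}

\subjclass[2020]{47B80; 05C80; 60J80; 82B44}
\keywords{Bienaym\'e--Galton--Watson tree, \ER{} random graph, graph Laplacian,
Lifshits tails, absolutely continuous spectrum, harmonic measure}

\maketitle

\section{Introduction}

This section fixes the setting, states the two theorems and compares them with
earlier work.

\subsection{Quenched spectral density of the Laplacian}

Fix $\lambda>1$. Let $\T$ be the Bienaym\'e--Galton--Watson tree (BGWT) with
root $o$ and offspring distribution $\mathrm{Poi}(\lambda)$. We write $\P^*$ for
its law, $\Lambda\coloneqq\P^*(|\T|<\infty)$ for the extinction probability and
$\P$ for the law conditioned on $|\T|=\infty$. The expectations are $\E^*$ and
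$\E$. The graph Laplacian $(\Delta_\T\psi)(x)\coloneqq\sum_{x'\sim
x}(\psi(x)-\psi(x'))$ is essentially self-adjoint on finitely supported
functions \cite{KL10}. Let $\sigma_\T\coloneqq\langle\delta_o,
\1_\bullet(\Delta_\T)\delta_o\rangle$ be its spectral measure at the root.

The average $\sigma_\lambda\coloneqq\E^*[\sigma_\T]$ is the limiting eigenvalue
distribution of the Laplacian on the \ER{} graphs $\mathcal G(N,\lambda/N)$.
Heydenreich, M\"uller and Terveer \cite[Thm.~1.4]{HMT26} proved that there are
$c_0,c_0'>0$ with
\begin{equation}\label{eq:HMT}
 \exp(-c_0'E^{-1/2})\le\sigma_\lambda(\,]0,E])\le\exp(-c_0E^{-1/2})
\end{equation}
for all small $E>0$. This behaviour was predicted in \cite{BR88} and proved for
$\lambda<1$ in \cite{KKM06}. Being an average, \eqref{eq:HMT} does not tell
whether the low-energy states are bound to the rare traps which create them, or
how strongly they are present at a typical vertex. Both questions concern the
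density of the absolutely continuous part of $\sigma_\T$,
\begin{equation}
 \varrho_\T(E)\coloneqq\frac1\pi\lim_{\eta\downarrow0}
 \Im\langle\delta_o,(\Delta_\T-E-i\eta)^{-1}\delta_o\rangle .
\end{equation}

Its asymptotics involves two constants. For $s\ge0$ let $\vartheta(s)$ be the
unique positive solution of
\begin{equation}\label{eq:theta}
 (1+s^2)\,\vartheta+\e^{-s^2\vartheta}=\lambda-\ln\lambda .
\end{equation}
The function $\vartheta$ is continuous, strictly decreasing and $O(s^{-2})$.
Let $\cC$ and $\cC'$ be the effective conductances from the root to infinity of
two independent trees with law $\P^*$. With the convention $0/0\coloneqq0$, we
define
\begin{equation}\label{eq:constants}
 \kappa_\lambda\coloneqq\int_0^\infty\vartheta(s)\,\d s,
 \qquad
 \fh_\lambda\coloneqq\frac{\lambda}{1-\Lambda}\,
 \E^*\Big[\frac{\cC\cC'\,\ln(1+\cC)}{\cC+\cC'+\cC\cC'}\Big].
\end{equation}
Both lie in $]0,\infty[$. Here is our main result.

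\begin{thm}\label{thm:main}
Let $\lambda>1$. There are $c>0$ and a deterministic Borel set
$\cE\subset\,]0,1[$ with $\Leb(\,]0,E]\setminus\cE)\le\exp(-cE^{-1/2})$ for
small $E$, such that for all $\delta>0$ and $m\in\N$
\begin{equation}\label{eq:main}
 \P\Big(\big|E^{3/2}\ln\varrho_\T(E)+\kappa_\lambda\fh_\lambda\big|>\delta\Big)
 =O(E^m)\qquad\text{as }\cE\ni E\downarrow0 .
\end{equation}
Moreover, for $\P$-almost every tree and all $\delta>0$, $m\in\N$, the bounds
\begin{equation}\label{eq:as}
 \exp\big(-(\kappa_\lambda\fh_\lambda+\delta)E^{-3/2}\big)\le\varrho_\T(E)\le
 \exp\big(-(\kappa_\lambda\fh_\lambda-\delta)E^{-3/2}\big)
\end{equation}
hold for all $E\in\,]0,E_1]$ outside a set of Lebesgue measure $O(E_1^m)$.
\end{thm}

\begin{rems}
\begin{longlist}
\item
The lower bound shows in particular that $\Delta_\T$ has absolutely continuous
spectrum in every neighbourhood of $0$, however close $\lambda$ is to $1$. The
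published existence results for absolutely continuous spectrum on BGWTs
\cite{Kel12,Bor15,AB23} require a concentrated offspring distribution, which
in the Poisson case means large $\lambda$. They do not reach the Lifshits tail.
The adjacency operator behaves differently. Its \emph{averaged} spectral measure
has an absolutely continuous part for every supercritical offspring law
\cite{BCS26}, but on slightly supercritical percolation clusters of regular
trees the operator itself has no absolutely continuous spectrum \cite{BO26}.

\item
The closest predecessor is the work of Aizenman and Warzel \cite{AW11,AW13}.
They discovered that resonances create absolutely continuous spectrum in a
Lifshits-tail regime of the Anderson model on a regular tree. Their argument
assumes a potential with a density and is qualitative. For non-rigorous
discussions of that regime see \cite{MD94,BST10}. We do not know of an earlier
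determination of the typical spectral density in such a regime, or even of its
exponent.

\item
The resonance mechanism of \cite{AW13} explains the formula. At energy $E$, about
$r^{-1-E/\fh_\lambda}$ vertices are coupled to the root with amplitude $r$. Each
of them carries a trap which resonates with precision $r$ with probability about
$r\exp(-\kappa_\lambda E^{-1/2})$. The expected number of resonances reaches one
at $r=\exp(-\kappa_\lambda\fh_\lambda E^{-3/2})$. We prove that this is exactly
the scale of the imaginary part of the Green function.

\item
The constant $\kappa_\lambda$ is the cost of the cheapest finite tree attached
by one edge and having ground-state energy about $E$, see
Section~\ref{sec:traps}. The constant $\fh_\lambda$ is the entropy of harmonic
measure \cite{LPP95}, counted per unit of time rather than per generation. Its
analogue on the $(k+1)$-regular tree is $(k-1)\ln k$, the asymptotic entropy of
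the random walk generated by the Laplacian.
\end{longlist}
\end{rems}

\subsection{Annealed spectral density and \ER{} random graphs}

The proof of the lower bound in \eqref{eq:HMT} uses eigenvalues of finite trees.
Our second result shows that the absolutely continuous spectrum alone has an
annealed tail of the same order.

\begin{thm}\label{thm:annealed}
Let $\lambda>1$. There is $c>0$ such that, as $\cE\ni E\downarrow0$,
\begin{equation}
 \exp\big(-(\kappa_\lambda+o(1))E^{-1/2}\big)\le\E[\varrho_\T(E)]
 \le\exp(-cE^{-1/2}).
\end{equation}
\end{thm}

\begin{rems}
\begin{longlist}
\item
By local weak convergence, $\varrho_\T(E)$ is the limit in law of the local
density of states at a uniform vertex of the giant cluster of
$\mathcal G(N,\lambda/N)$, when first $N\to\infty$ and then $\eta\downarrow0$.
The two theorems show that its typical value and its mean differ even in the
Lifshits exponent.

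\item
We make no statement about the singular part of $\sigma_\T$, about energies
outside $\cE$, or about energies which vanish with $N$. Equating the scale in
\eqref{eq:as} with $1/N$ suggests a crossover from localised to delocalised
eigenvectors of the giant cluster near
$E=(\kappa_\lambda\fh_\lambda/\ln N)^{2/3}$. We leave this as a conjecture.
\end{longlist}
\end{rems}

\subsection{Organisation of the paper}

Section~\ref{sec:tree} treats the tree at zero energy. In
Section~\ref{sec:regular} we use \eqref{eq:HMT} to construct $\cE$, and show that
the smoothed law of the Green function converges in total variation as
$E\downarrow0$. This replaces the missing density of the disorder.
Section~\ref{sec:traps} identifies $\kappa_\lambda$. The two halves of
Theorem~\ref{thm:main} are proved in Section~\ref{sec:proof}, and
Theorem~\ref{thm:annealed} in Section~\ref{sec:annealed}.

From now on we write $\kappa$ and $\fh$ for the constants \eqref{eq:constants}.
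The letters $c,c'$ denote positive constants which may change from line to line
and do not depend on $z=E+i\eta$. The norm of a measure is its total variation.

\section{Properties of the Poisson BGWT}\label{sec:tree}

\subsection{Recursion and finite trees}

For $v\in\T$ let $\T_v$ be the subtree of descendants of $v$, rooted at $v$. For
$\eta>0$ we put
\[
 G_v\coloneqq\langle\delta_v,(\Delta_{\T_v}-z)^{-1}\delta_v\rangle,\qquad
 y_v\coloneqq1/G_v,\qquad I_v\coloneqq-\Im y_v,\qquad
 f(y)\coloneqq\frac y{1+y}.
\]
The index $o$ is usually omitted. The Schur complement formula gives
\begin{equation}\label{eq:rec}
 y_v=-z+\sum_wf(y_w),\qquad I_v=\eta+\sum_w\frac{I_w}{|1+y_w|^2},
\end{equation}
where $w$ runs over the children of $v$. For $h\ge0$ not depending on vertex
labels, the Mecke formula states that
\begin{equation}\label{eq:mecke}
 \E^*\sum_{w\text{ child of }o}h(\T_w,\T\setminus\T_w)=\lambda\,\E^*h(\T,\T').
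\end{equation}
A prime on a random object always refers to an independent copy. Under $\P$, the
root has $k$ children with infinite subtrees with a probability $p_k$, which is
positive for every $k\ge1$. These subtrees are independent with law $\P$.
Removing them leaves an independent tree conditioned on extinction. Recall also
that $\lambda\Lambda<1$.

\begin{lem}\label{lem:finite}
\begin{longlist}
\item If $|\T|=n\le E^{-1/2}/4$, then $En\le-y(E)\le En(1+4En^2)$.
\item For $s\ge0$ and $\xi\in[0,1]$,
\[
 \lambda\,\E^*\big[\e^{\xi\vartheta(s)(s^2+|\T|)};\,|\T|<\infty\big]
 \le(\lambda\Lambda)^{1-\xi},
\]
with equality for $\xi=1$.
\end{longlist}
\end{lem}

\begin{proof}
(i) We have $(1-2En)^{-n}\le1+4En^2\le2$. Induction on the height $j$ of $\T_v$
in \eqref{eq:rec} gives $E|\T_v|\le-y_v\le E|\T_v|(1-2En)^{-j}$.

(ii) The total progeny satisfies
$\lambda\P^*(|\T|=n)=(\lambda\e^{-\lambda})^nn^{n-1}/n!$, and
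$\sum_{n\ge1}(t\e^{-t})^nn^{n-1}/n!=t$ for $t\in[0,1]$. By \eqref{eq:theta},
$t=\e^{-s^2\vartheta(s)}$ solves $t\e^{-t}=\lambda\e^{\vartheta(s)-\lambda}$.
This is the case $\xi=1$. H\"older's inequality gives the rest.
\end{proof}

\subsection{The conductance}

Let $\Gamma_k\coloneqq\int s^{-k}\sigma_\T(\d s)$. An infinite tree has no
eigenvalue at $0$. Hence \eqref{eq:HMT} and Jensen's inequality show that each
$\Gamma_k$ has moments of all orders under $\P$. For infinite trees we have
$\cC=1/\Gamma_1\le\deg(o)$, and we put $Y\coloneqq\cC^2\Gamma_2\ge1$. For finite
trees $\cC=0$, and we put $Y\coloneqq|\T|$. In both cases $y(-s)=\cC+sY+o(s)$ as
$s\downarrow0$. Therefore
\begin{equation}\label{eq:rec0}
 \cC_v=\sum_wf(\cC_w),\qquad Y_v=1+\sum_w\frac{Y_w}{(1+\cC_w)^2}.
\end{equation}
Let $\nu_0$ and $\alpha_0$ be the laws of $\cC$ and $f(\cC)$ under $\P$. The use
of Li's theorem in the next proof follows the same lines as in \cite{BCS26}.

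\begin{lem}\label{lem:ac}
The measures $\nu_0$ and $\alpha_0$ are absolutely continuous. For every compact
$\mathcal K\subset\,]0,\infty[$ there are $k_0\in\N$ and $c>0$ such that every
density $\alpha\ge0$ with $\|\alpha\|\le1$ and $\|\alpha-\alpha_0\|\le c$ obeys
$\sum_{k=2}^{k_0}\alpha^{*k}\ge c$ everywhere on $\mathcal K$.
\end{lem}

\begin{proof}
We use the following special case of \cite[Thm.~1.5]{Li22}. Suppose that a random
matrix in $\mathrm{SL}_2(\R)$ has a finite moment of some positive order and that
its support generates a Zariski dense subgroup. Then there is $\epsilon>0$ such
that its stationary measure $\nu$ on the projective line satisfies
$\int\e^{it\psi}\chi\,\d\nu=O(|t|^{-\epsilon})$ for all real $C^2$-functions
$\psi,\chi$ with $\psi'\ne0$ on the support of $\chi$.

Let $w$ be the first child of $o$ with infinite subtree. Then
$W\coloneqq\cC-f(\cC_w)\le\deg(o)$ is independent of $\cC_w$. So $\nu_0$ is
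stationary for $y\mapsto f(y)+W$, the projective action of
$\left(\begin{smallmatrix}1&1\\W&1+W\end{smallmatrix}\right)$. Since
$0<\P(W=0)<1$, the generated group contains non-trivial upper and lower unipotent
matrices and is Zariski dense. Taking $\chi=1$ and $\psi=f$ near the arc
$[0,\infty]$, we see that the Fourier transform of $\alpha_0$ decays
polynomially. Thus $\alpha_0^{*k}$ has a density for large $k$. As
$\nu_0=\sum_kp_k\alpha_0^{*k}$, the common mass $t$ of the singular parts of
$\nu_0$ and $\alpha_0$ satisfies $t<1$ and $t\le\sum_kp_kt^k$. Hence $t=0$.

Let $\alpha_1\coloneqq\min\{\alpha_0,1\}$. Its support contains arbitrarily small
positive numbers, because the tree may start with a long path. For $k\ge2$ the
function $\alpha_1^{*k}$ is continuous. Given $\theta>0$, choose an open interval
in $]0,\theta[$ on which $\alpha_1^{*2}>0$, and a point $t>0$ of the support of
$\alpha_1$ smaller than its length. Then $\theta-jt$ lies in this interval for
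some $j$, whence $\alpha_1^{*(2+j)}(\theta)>0$. The claim follows from
compactness and from
$\|\alpha_1^{*k}-\min\{\alpha,\alpha_1\}^{*k}\|_\infty\le k\|\alpha-\alpha_0\|$.
\end{proof}

\subsection{The harmonic ray}

For $t\ge0$ let
\[
 \varphi(t)\coloneqq\E^*\Big[\frac{\cC}{t+\cC}\Big],\qquad
 \Phi(t)\coloneqq\E^*\Big[\frac{f(\cC)}{t+f(\cC)}\Big].
\]
Both functions are positive and decreasing, with bounded first and second
derivatives, and $\Phi(t)\le\min\{1,1/t\}$. A direct computation and
\eqref{eq:mecke} give
\begin{equation}\label{eq:phi}
 \varphi(f(t))=(1+t)\Phi(t),\qquad\lambda\,\E^*\Phi(t+\cC)=\varphi(t),\qquad
 \varphi(0)=1-\Lambda .
\end{equation}
For $x\in\T$ with ancestral line $o=x_0,\dots,x_n=x$ we put $|x|\coloneqq n$ and
$u^0(x)\coloneqq\prod_{k=1}^n(1+\cC_{x_k})^{-1}$. By \eqref{eq:rec0},
$u^0(x)\cC_x$ is a flow. So there is a probability measure $\Q$ on trees with a
distinguished ray $(x_n)$ such that
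\[
 \Q(\T\in A,\,x_n=x)=
 \frac{\E^*[\Phi(\cC)\,u^0(x)\,\cC_x;\ \T\in A,\,x\in\T]}{\E^*[\cC\Phi(\cC)]}.
\]
This is the harmonic ray of \cite{LPP95}. The explicit stationary weight is due
to Lin \cite{Lin19} and Rousselin \cite{Rou18}.

\begin{lem}\label{lem:ray}
Under $\Q$ the sequence $(\T_{x_n})_{n\ge0}$ is stationary, and its marginal has
a bounded density with respect to $\P$. Furthermore,
\begin{align}
 \lambda\,\E^*[\cC\Phi(\cC)\ln(1+\cC)]&=(1-\Lambda)\,\fh,\label{eq:id1}\\
 \lambda\,\E^*\big[\cC\Phi(\cC)\,Y/(1+\cC)\big]&=1-\Lambda,\label{eq:id2}\\
 \lambda^2\,\E^*\big[f(\cC)\,Y'\,|\tfrac{\d\Phi}{\d t}(f(\cC)+\cC')|\big]
 &=1-\Lambda.\label{eq:id3}
\end{align}
\end{lem}

\begin{proof}
The sequence is a Markov chain, and $\cC\Phi(\cC)\le1$. Its initial law is
invariant because, by \eqref{eq:mecke} and \eqref{eq:phi},
\[
 \E^*\sum_w\Phi(\cC)f(\cC_w)h(\T_w)=\E^*[\varphi(f(\cC))f(\cC)h(\T)]
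 =\E^*[\cC\Phi(\cC)h(\T)].
\]
Identity \eqref{eq:id1} is the definition of $\fh$. Inserting \eqref{eq:rec0} and
computing as above, we get
$\E^*[\Phi(\cC)Y]=(1-\Lambda)/\lambda+\E^*[\Phi(\cC)Y/(1+\cC)]$, which is
\eqref{eq:id2}.

For \eqref{eq:id3}, write $a_w\coloneqq f(\cC_w)$ and
$\dot a_w\coloneqq Y_w/(1+\cC_w)^2$ for the children of $o$. By two applications
of \eqref{eq:mecke}, the left-hand side is the $\P^*$-integral over $\{\cC>0\}$ of
\[
 \sum_{v\ne w}\frac{a_va_w(Y-\dot a_v-\dot a_w)}{\cC^2}
 =1+\sum_w\frac{\dot a_w(\cC-a_w)^2-a_w^2(Y-\dot a_w)}{\cC^2}.
\]
The last sum has integral
$\lambda\E^*[(Y\cC'^2-Y'\cC^2)/(\cC+\cC'+\cC\cC')^2]$, which vanishes by
symmetry.
\end{proof}

\section{Regular energies and consequences}\label{sec:regular}

\begin{defn}
The \emph{smoothed law} of a complex random variable $w$ is the law of
$\Re w+Z\Im w$, where $Z$ is an independent standard Cauchy variable. We write
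$\nu_z$ and $\alpha_z$ for the smoothed laws of $y(z)$ and $f(y(z))$ under $\P$.
For $\eta=0$ all quantities are understood as boundary values. In this case we
put $V\coloneqq\Re y+Z\Im y$ and denote its law under $\P^*$ by $\fm$.
\end{defn}

Smoothing replaces a point by its harmonic measure on the real line. As in
Lloyd's model \cite{Llo69}, it commutes with real M\"obius maps and with sums of
independent variables in the closed lower half-plane. In particular, if the $V_j$
have law $\fm$, $N$ has law $\mathrm{Poi}(\lambda)$ and all are independent, then
\begin{equation}\label{eq:real}
 V\overset{\mathrm d}=-E+\sum_{j=1}^Nf(V_j).
\end{equation}

\begin{lem}\label{lem:regular}
There is a Borel set $\cE$ as large as claimed in Theorem~\ref{thm:main} such
that, for $E\in\cE$, the value $y(E+i0)\in\mathbb C\setminus\{0,-1\}$ exists
$\P^*$-almost surely, and the following holds as $\cE\ni E\downarrow0$.
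\begin{longlist}
\item $\P\big(|y(z)-\cC+zY|>|z|^{3/2}\big)=O(E^m)$ for every $m$, uniformly in
$\eta\in[0,\sqrt E]$.
\item $\E^*\min\{1,|V-\cC+EY|\}=O(E^{3/2})$.
\item $\P(V\le0)+\E[\varrho_\T(E)]\le\exp(-cE^{-1/2})$.
\end{longlist}
\end{lem}

\begin{proof}
The statement on boundary values holds for almost every $E$ by the theory of
Herglotz functions and Fubini's theorem. Let $\hat E$ be the power of $2$ in
$[2E,4E[$ and $\tau\coloneqq\exp(-c_0\hat E^{-1/2}/4)$. Split $G=G^<+G^>$ by
restricting $\sigma_\T$ to $[0,\hat E]$ and to its complement. The weak-type
maximal inequality for Cauchy transforms \cite[Chap.~III]{Gar07} says that
\[
 \Leb\Big\{E:\sup_{\eta>0}\Big|\int\frac{\sigma(\d s)}{s-z}\Big|>t\Big\}
 \le\frac{c'\|\sigma\|}t
\]
for every finite measure $\sigma$. By \eqref{eq:HMT},
$\E\,\sigma_\T([0,\hat E])\le c'\tau^4$. Hence, after removing a set of measure
$O(\tau^2)$ from each dyadic interval, we have
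\[
 \P\big(\sup\nolimits_{\eta>0}|G^<(z)|>\tau\big)\le\tau
 \quad\text{and}\quad\E[\varrho_\T(E)]\le\tau .
\]
This defines $\cE$.

Expanding $1/(s-z)$ gives $|G^>-\Gamma_1-z\Gamma_2|\le20|z|^2\Gamma_3$. Outside an
event of probability $O(E^m)$, both $\deg(o)$ and $\Gamma_3$ are at most
$E^{-1/100}$. Taking reciprocals then yields
$y=\cC-zY+O(|z|^2E^{-1/10})$, and (i) follows.

For $\eta=0$ the term $G^>$ is real, and given $\T$ the variable $1/V$ is
distributed as $\Re G+Z\Im G$. So $|1/V-G^>|\le2\sqrt\tau$ outside an event of
probability $2\sqrt\tau$. The same expansion proves (ii) on infinite trees, and
Lemma~\ref{lem:finite} proves it on finite ones. Finally,
$\int s\,\sigma_\T(\d s)=\deg(o)$ and the Cauchy--Schwarz inequality give
$G^>\ge\sigma_\T(\,]\hat E,\infty[\,)^2/\deg(o)$. This exceeds $2\sqrt\tau$
outside an event of probability $O(\sqrt\tau)$, which proves (iii).
\end{proof}

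In the rest of the paper $E\in\cE$ is small, and all limits refer to
$\cE\ni E\downarrow0$.

\begin{lem}\label{lem:TV}
We have $\sup_{0\le\eta\le\sqrt E}\|\nu_z-\nu_0\|\to0$.
\end{lem}

\begin{proof}
Put $D(z)\coloneqq\|\nu_z-\nu_0\|=\|\alpha_z-\alpha_0\|$. First let
$\eta=\sqrt E$. By Lemma~\ref{lem:regular}(i), $(y-\cC+i\eta Y)/\eta\to0$ in
probability. So $\nu_z$ is within $o(1)$ in norm of the law of $\cC+\eta YZ$. We
round $Y$ to a fine discrete grid, which changes this law by an arbitrarily small
amount, uniformly in $\eta$. On each level set of the rounded variable the law of
$\cC$ has a density, and the Poisson kernel is an approximate identity in $L^1$.
Thus $D(E+i\sqrt E)\to0$.

By Scheff\'e's lemma, $D$ is continuous in $\eta>0$. It is lower semicontinuous
at $\eta=0$. If the claim fails, there are therefore $t\in\,]0,1[$ and a sequence
of admissible points $z\to0$ with $D(z)=t$. By \eqref{eq:rec},
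\[
 \nu_z=\omega_z*\sum_kp_k\,\alpha_z^{*k},
\]
where $\omega_z$ is the smoothed law of $y(z)$ given extinction. We have
$\omega_z\to\delta_0$ and $\alpha_z\to\alpha_0$ weakly. Write
\[
 \alpha_z^{*k}=(\alpha_z-\alpha_0)^{*k}
 +\alpha_0*\sum_{j=0}^{k-1}\alpha_z^{*j}*(\alpha_z-\alpha_0)^{*(k-1-j)} .
\]
Convolution with $\alpha_0\in L^1$ turns weak convergence of probability measures
into norm convergence. Hence
$\limsup\|\omega_z*\alpha_z^{*k}-\alpha_0^{*k}\|\le t^k$. We arrive at the
contradiction $t\le\sum_kp_kt^k<t$.
\end{proof}

The next lemma shows that $\ln I$ is concentrated. We set
$\Omega\coloneqq\exp(E^{-1/4})$.

\begin{lem}\label{lem:conc}
Fix $m\in\N$. For small $E$, all $\eta\in[0,\sqrt E]$ and all $s>0$, the bound
$\P(I\ge s)\ge E^m$ implies $\P(I\ge s/\Omega)\ge1-E^m$.
\end{lem}

\begin{proof}
Let $t_j\coloneqq\P(I<E^js)$. Lemma~\ref{lem:regular}(i) gives
$\P(|1+y|^2>1/E)\le E^{3m}$. So \eqref{eq:rec} implies
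$t_{j+1}\le\sum_kp_k(t_j+E^{3m})^k$. As long as $t_j\in[E^m,1-E^m]$, this is at
most $t_j-ct_j(1-t_j)$. Therefore $t_j\le E^m$ for some $j=O(|\ln E|)$.
\end{proof}

\section{The cost of a trap}\label{sec:traps}

Traps are recognised by negative values of $V$. We first bound their probability
from above, and then construct traps of matching probability. For a measure
$\mathfrak n$ let $Q\mathfrak n\coloneqq\lambda\,(f_*\mathfrak n)*\fm$, and let
$Q_0\mathfrak n$ be its restriction to $[-1,0]$.

\begin{lem}\label{lem:transient}
There is $n\in\N$ such that $\|Q_0^n\mathfrak n\|\le\|\mathfrak n\|/2$ for small
$E$ and all positive measures $\mathfrak n$ on $[-1,0]$.
\end{lem}

\begin{proof}
The quantity $\|Q_0^n\delta_t\|$ is $\lambda^n$ times the probability that the
chain $t\mapsto f(t)+V$ stays in $[-1,0]$ for $n$ steps. This is a closed
condition on $(t,V_1,\dots,V_n)$, and $\fm$ converges weakly to the law
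$\Lambda\delta_0+(1-\Lambda)\nu_0$ of $\cC$. Let $h_n(t)$ be the same quantity
with $\cC$ in place of $V$. By the portmanteau theorem it suffices to show that
$\sup h_n\to0$.

By Lemma~\ref{lem:ac}, $\lambda$ times the law of $\cC$ is the sum of a bounded
density and a measure of mass $\gamma<1$. So
$\sup h_{n+1}\le\gamma\sup h_n+c'\int h_n$. In the variable $b=-t$, the inverse
of a step is $b\mapsto f(b+\cC)$, which preserves $[0,1]$. A change of variables
gives $\int h_n=\int_0^1A^n1\,\d b$, where
$Ah(b)\coloneqq\lambda\E^*[(1+b+\cC)^{-2}h(f(b+\cC))]$. By \eqref{eq:phi},
\[
 A\varphi(b)=\lambda\,\E^*\big[\Phi(b+\cC)/(1+b+\cC)\big]\le(1-c)\varphi(b)
 \qquad\text{on }[0,1].
\]
Hence $\int h_n\to0$, and so $\sup h_n\to0$.
\end{proof}

Given $M\ge1$ and $\xi\in[0,1[$, we define
\[
 \ell(t)\coloneqq\xi E^{-1/2}\int_0^{\min\{t/\sqrt E,\,M\}}\vartheta(s)\,\d s,
 \qquad t\ge0 .
\]
This function is non-decreasing and concave, hence subadditive. We write
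$v_-\coloneqq\max\{-v,0\}$. For every $\xi'<1$ there is $\gamma_1<1$ such that,
for small $E$ and all $s\ge0$,
\begin{equation}\label{eq:small}
 \lambda\int_{[-E^{3/4},0[}\exp\big(\xi'\vartheta(s)(s^2+v_-/E)\big)\,\fm(\d v)
 \le\gamma_1 .
\end{equation}
Indeed, the integrand is at most $\exp(c'E^{-1/4})$. By
Lemmas~\ref{lem:finite} and~\ref{lem:regular}(iii), apart from an event of
probability $\exp(-cE^{-1/2})$, these values of $V$ come from finite trees with
$V_-/E\le(1+o(1))|\T|$. For those, Lemma~\ref{lem:finite}(ii) applies. From
Lemmas~\ref{lem:finite} and~\ref{lem:TV} we also obtain
\begin{equation}\label{eq:nonconc}
 \sup_{t\ge0}\fm\big([t,t+2M\sqrt E]\big)\to0 .
\end{equation}

\begin{lem}\label{lem:tail}
For fixed $M$ and $\xi<1$ we have
$\int_{v<-E^{3/4}}\e^{\ell(v_-)}\,\fm(\d v)\to0$.
\end{lem}

\begin{proof}
Fix $\xi_*<\xi''<\xi'<1$. All estimates are uniform in $\xi\in[0,\xi_*]$. Let
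$B\coloneqq\,]-\infty,-M\sqrt E[$ and $D\coloneqq[-M\sqrt E,-E^{3/4}[$. Split the
integral accordingly as $t=t_B+t_D$. Let $\fm_B$ and $\fm_D$ be the restrictions
of $\fm$ to $B\,\cap\,]-1,0[$ and to $D$. Let $\mathfrak s$ be the law of the
right-hand side of \eqref{eq:real} on the event that no $V_j$ lies in
$]-1,-E^{3/4}[$. The union bound and the Mecke formula give
\begin{equation}\label{eq:decomp}
 \fm\le\mathfrak s+Q\fm_D+Q\fm_B .
\end{equation}

\emph{First term.} On the event defining $\mathfrak s$, the ratio $V_-/E$ is at
most $1+(1+o(1))\sum_j(V_j)_-/E$, where only $V_j\in[-E^{3/4},0[$ are counted. By
\eqref{eq:small} with $s=0$ and the formula for exponential moments of Poisson
sums, $\int\exp(\xi''\vartheta(0)v_-/E)\,\mathfrak s(\d v)$ is bounded. As
$\ell(v_-)\le\xi_*\vartheta(0)v_-/E$, it follows that
$\int_{B\cup D}\e^{\ell(v_-)}\mathfrak s(\d v)=o(1)$.

\emph{Second term.} Let $w=-s\sqrt E\in D$. The increment
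$\ell((f(w)+v)_-)-\ell(w_-)$ is at most $\xi'\vartheta(s)(s^2+v_-/E)$ by
concavity, and at most $c'+\ell(v_-)$ by subadditivity. We use the first bound
and \eqref{eq:small} for $v\in[-E^{3/4},0[$, and the second one otherwise.
Values $v\ge0$ matter only if $v\le2M\sqrt E$, and are covered by
\eqref{eq:nonconc}. This gives
\[
 \int_{B\cup D}\e^{\ell(v_-)}\,Q\fm_D(\d v)\le(\gamma_1+c't+o(1))\,t_D .
\]

\emph{Third term.} A step from $B\,\cap\,]-1,0[$ into $D$ requires $V$ to be
positive and to lie in a given interval of length at most $M\sqrt E$. By
\eqref{eq:nonconc}, $Q\fm_B$ contributes $o(1)\,t_B$ to $t_D$. To bound $t_B$,
restrict \eqref{eq:decomp} to $B\,\cap\,]-1,0[$ and iterate it.
Lemma~\ref{lem:transient} yields $\|\fm_B\|\le c'(\mathfrak s+Q\fm_D)(B)$. By
\eqref{eq:decomp}, a bound of the same form holds for $\fm(B)$. Note that
$\ell(v_-)$ is constant on $B$.

Altogether, if $t\le1$, then
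\[
 t_B\le o(1)+c't_D,\qquad t_D\le o(1)+(\gamma_1+c't+o(1))\,t_D+o(1)\,t_B .
\]
So there is $t_0>0$ such that $t\le t_0$ implies $t=o(1)$. Now $t$ is continuous
in $\xi$, and $t=o(1)$ for $\xi=0$. Hence $t=o(1)$ on all of $[0,\xi_*]$.
\end{proof}

Given $b_0=b\ge0$ and real numbers $v_1,v_2,\dots$, put
$b_k\coloneqq f(b_{k-1}+v_k)$. We say that $b$ \emph{exits at step $n$} if $n$ is
the first index with $b_{n-1}+v_n<0$.

\begin{lem}\label{lem:exit}
For every $\kappa'<\kappa$ there are $H>1$ and $\gamma<1$ with the following
property. For small $E$ one can write $\lambda\fm=g(v)\,\d v+\fr$, where
$0\le g\le H\1_{[1/H,H]}$ and $\fr$ is a positive measure of mass at most
$\gamma$, such that with $J\coloneqq[f(1/H),2]$
\[
 \sum_{n\ge1}\fr^{\otimes n}\{\text{some }b\in J\text{ exits at step }n\}
 \le\exp(-\kappa'E^{-1/2}).
\]
\end{lem}

\begin{proof}
Choose $M$ and $\xi<\xi'<1$ with $\xi\int_0^M\vartheta>\kappa'$. Let $\delta>0$ be
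small. By Lemma~\ref{lem:TV}, for large $H$ we can choose $g$ so that it captures
all but mass $\delta$ of the contribution of infinite trees to $\lambda\fm$. Then
$\|\fr\|\le\gamma\coloneqq\lambda\Lambda+\delta$ and
$\fr([0,\infty[\,)\le2\delta$.

We claim that for every $b=s\sqrt E\ge0$
\begin{equation}\label{eq:super}
 \int\exp\big[\ell(b)-\ell\big(f(\max\{b+v,0\})\big)\big]\,\fr(\d v)\le1 .
\end{equation}
The exponent is always at most $c'+\ell(v_-)$, with $c'$ independent of $\delta$.
So $v\ge0$ contributes $O(\delta)$, and $v<-E^{3/4}$ contributes $o(1)$ by
Lemma~\ref{lem:tail}. Let $v\in[-E^{3/4},0[$. If $s>M+1$, the exponent vanishes.
If $s\le M+1$, the argument of $\ell$ decreases by at most $b^2+v_-=o(\sqrt E)$.
By continuity of $\vartheta$ the exponent is then at most
$\xi'\vartheta(s)(s^2+v_-/E)$. In both cases \eqref{eq:small} bounds the
contribution by $\gamma_1$. This proves \eqref{eq:super} for small $\delta$.

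Let $w_k$ be the $\fr^{\otimes k}$-measure of the event that $f(1/H)$ exits at
step $k$. Iterating \eqref{eq:super} gives
$\sum_kw_k\le\e^{-\ell(f(1/H))}=\exp(-\xi E^{-1/2}\int_0^M\vartheta)$. By
monotonicity no point of $J$ exits earlier than $f(1/H)$. So the $n$th term in
the claim is at most $\sum_{k\le n}w_k\gamma^{n-k}$.
\end{proof}

\begin{lem}\label{lem:trap}
Let $\kappa'>\kappa$. For small $E$, the following event has $\P^*$-probability
at least $\exp(-\kappa'E^{-1/2})$: the tree has at most $1/E$ vertices and height
at most $c'E^{-1/2}$, all $y_v(E)$ lie in $[-\frac12,0]$, and
$y_o(E)\le-\frac14$.
\end{lem}

We call such a tree a \emph{trap}. It satisfies $f(y(E))\in[-1,-\frac13]$.

\begin{proof}
By iteration of \eqref{eq:mecke}, a tree with a marked vertex is obtained by
joining the roots of independent trees along a path. Up to an overall factor
$\lambda$, each of these pieces $\T'$ carries the weight $\lambda\P^*$. We start
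with $y=0$ at the marked end. Each new piece changes $y$ into $f(y)+y'$. A step is
\emph{bare} if $|\T'|=1$, and then has weight $\lambda\e^{-\lambda}$. Write
$y=-s\sqrt E$ and fix a large $M$.

First we make bare steps until $s\ge1/M$. This takes at most
$E^{-1/2}/M+1$ steps.

Next, until $s\ge M$, we draw each piece from
$\lambda\e^{\vartheta(s)(s^2+|\T'|)}\1_{\{|\T'|<\infty\}}\P^*$. This is a
probability measure by Lemma~\ref{lem:finite}(ii). Under it $|\T'|$ has uniformly
exponential tails, since $\vartheta(s)\le\vartheta(1/M)<\vartheta(0)$. If
$|\T'|\le E^{-1/8}$, Lemma~\ref{lem:finite}(i) shows that $s$ grows by at least
$\sqrt E(s^2+|\T'|)$ and at most $E^{1/4}$. Hence, with probability at least
$1/2$, this stage ends within $ME^{-1/2}+1$ steps and uses only such pieces. In
that case $\sqrt E\sum\vartheta(s)(s^2+|\T'|)$ is bounded by a Riemann sum of
$\vartheta$, and so by $\kappa+o(1)$. Undoing the tilt, these sequences have total
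weight at least $\exp(-(\kappa+o(1))E^{-1/2})$.

Finally we make bare steps until $y\le-\frac14$. Each lowers $1/|y|$ by at least
one, so at most $E^{-1/2}/M$ are needed. The last value is at least
$-\frac13-E$.

The resulting tree is a trap. It has been counted at most $|\T|\le1/E$ times.
Taking $M$ large proves the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Upper bound}

Here $\eta=0$. Fix $0<\kappa'<\kappa$ and $0<\fh'<\fh$, take $H,\gamma,g,\fr,J$
from Lemma~\ref{lem:exit}, and set
\[
 \varepsilon\coloneqq E/\fh',\qquad\beta\coloneqq(1+\varepsilon)/2,\qquad
 p\coloneqq1/\beta .
\]
We estimate a fractional moment, in the spirit of \cite{AM93}, by means of the
linearised operator of \cite{AAT73}. The map
$Uh(t)\coloneqq|1+t|^{-2\beta}h(f(t))$ is an isometry of $L^p(\R)$; isometries of
this kind are also exploited in \cite{BO26}. We define
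\[
 Kh(b)\coloneqq\lambda\int Uh(b+v)\,\fm(\d v)=Sh(b)+Rh(b),
\]
where $S$ and $R$ correspond to $g\,\d v$ and $\fr$. Thus
$\|R\|_{p\to p}\le\gamma$. For $b\ge0$ we split $R=R_++R_-$ according to whether
$b+v\ge0$ or not. The operator $K_+\coloneqq S+R_+$ acts on functions on $[0,2]$.

\begin{lem}\label{lem:pressure}
For small $E$ and all $n$ we have $K_+^n1\le c'(1-cE)^n$ on $[0,2]$.
\end{lem}

\begin{proof}
By \eqref{eq:phi},
$P\chi(b)\coloneqq\lambda\E^*[\Phi(b+\cC)\chi(f(b+\cC))]/\varphi(b)$ is a Markov
operator on $C([0,2])$. It satisfies Doeblin's condition, since the density of
$\nu_0$ is bounded below on $[1,4]$ by Lemma~\ref{lem:ac}. With $a=f(\cC)$, the
measure $\mathfrak p(\chi)\coloneqq\E^*[a\varphi(a)\chi(a)]$ is invariant by
\eqref{eq:mecke} and \eqref{eq:phi}. Consider
\[
 r(b)\coloneqq\frac\lambda{\varphi(b)}\,
 \E^*\Big[Y\,\big|\tfrac{\d\Phi}{\d t}(b+\cC)\big|
 -\frac1{\fh'}\,\Phi(b+\cC)\ln(1+b+\cC)\Big].
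\]
By \eqref{eq:id3}, \eqref{eq:mecke} and \eqref{eq:id1},
$\lambda\,\mathfrak p(r)=(1-\Lambda)(1-\fh/\fh')<0$. Let
$\bar r\coloneqq\mathfrak p(r)/\mathfrak p(1)$. The series
$\chi\coloneqq\sum_{n\ge0}P^n(r-\bar r)$ converges uniformly, and
$P\chi+r=\chi+\bar r$.

Put $\varphi_E\coloneqq\varphi\,(1+E\chi)$. For $t\ge0$ we have
$U\varphi_E(t)=(1+t)^{-\varepsilon}\Phi(t)(1+E\chi(f(t)))$. Extend $\Phi$ to a
bounded non-negative function on $\R$ with two bounded derivatives, and extend
the other two factors by their values at $0$. We may then drop the restriction
$b+V\ge0$. Expanding to first order with Lemma~\ref{lem:regular}(ii), we obtain
uniformly on $[0,2]$
\[
 K_+\varphi_E\le\varphi\,\big(1+E(P\chi+r)+o(E)\big)
 \le(1+E\bar r/2)\,\varphi_E .
\]
Since $\bar r<0$ and $\varphi_E$ is bounded above and below, the claim follows.
\end{proof}

\begin{lem}\label{lem:upper}
Let $X\coloneqq I/(|y|^2+|1+y|^2)$. Then
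\[
 \big(\E^*[X^\beta]\big)^{1/\beta}\le\exp\big(-(\kappa'\fh'+o(1))E^{-3/2}\big).
\]
\end{lem}

\begin{proof}
\emph{Setup.} Let $F(b)\coloneqq\E^*[I^\beta|y+b|^{-2\beta};\,I>0]$ for $b\in\R$.
Minkowski's inequality gives $\|F\|_p\le\pi^\beta$. With $a=f(y)$ we have
\begin{equation}\label{eq:UF}
 UF(t)=\E^*\big[|\Im a|^\beta|a+t|^{-2\beta};\,I>0\big],\qquad
 X=\frac{|\Im a|}{1+|a|^2}.
\end{equation}
By \eqref{eq:rec}, $I^\beta\le\sum_w|\Im f(y_w)|^\beta$. So \eqref{eq:mecke} yields
$F(b)\le\lambda\E^*[|\Im a|^\beta|a+b+y'|^{-2\beta};\,I>0]$. The integrand is
bounded and subharmonic as a function of $y'$ in the lower half-plane. Replacing
the law of $y'$ by its smoothed law therefore increases the expectation, and
\begin{equation}\label{eq:sub}
 F\le KF\qquad\text{almost everywhere.}
\end{equation}

\emph{$F$ is small on $J$.} Let $F_0\coloneqq\sum_{n\ge1}R_+^{n-1}R_-F$. The $n$th
term is an $\fr^{\otimes n}$-integral of isometric images of $F$, cut off to those
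$b$ which exit at step $n$. By Minkowski's inequality and Lemma~\ref{lem:exit},
\[
 \|\1_JF_0\|_p\le\exp(-\kappa'E^{-1/2})\,\|F\|_p .
\]
Since $\|R_+^nF\|_p\to0$, iteration of \eqref{eq:sub} gives
$F\le F_0+\sum_{n\ge0}R_+^nSF$ on $[0,2]$. We insert this inequality into itself
$j$ times and collect the words in $S$ and $R_+$. This yields
\[
 F\le F_0+\sum_{n\ge0}K_+^nSF_0+\sum_{n\ge j}K_+^nSF .
\]
For $b\ge0$, H\"older's inequality gives $Sh(b)\le c'\|\1_Jh\|_p$. By
Lemma~\ref{lem:pressure} the last sum vanishes as $j\to\infty$, and
\begin{equation}\label{eq:up1}
 \|\1_JF\|_p\le c'E^{-1}\exp(-\kappa'E^{-1/2})\,\|F\|_p .
\end{equation}

\emph{The norm of $F$.} By \eqref{eq:sub}, $(1-\gamma)\|F\|_p\le\|SF\|_p$. The
function $U(\1_{\R\setminus J}F)$ is supported in $[-2,1]$. Young's inequality
therefore gives
\[
 \|SF\|_p\le\lambda\|\1_JF\|_p+\|g\|_p\int_{-2}^1UF(t)\,\d t .
\]
The first term is absorbed by means of \eqref{eq:up1}. For the second we use
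\eqref{eq:UF}. If $|a|\le4$, the $t$-integral is at most
$|\Im a|^{1-\beta}\int_\R(1+t^2)^{-\beta}\d t\le c'\varepsilon^{-1}X^{1-\beta}$.
Otherwise it is at most $c'X^\beta\le c'X^{1-\beta}$. With Jensen's inequality,
\begin{equation}\label{eq:up2}
 \|F\|_p\le c'E^{-1}\,\E^*[X^{1-\beta}]
 \le c'E^{-1}\big(\E^*[X^\beta]\big)^{(1-\beta)/\beta}.
\end{equation}

\emph{Conclusion.} By \eqref{eq:UF},
$\|\1_JF\|_p\ge\|\1_{[1,2]}UF\|_p\ge c\,\E^*[X^\beta]$. Together with
\eqref{eq:up1} and \eqref{eq:up2}, this gives
\[
 \big(\E^*[X^\beta]\big)^{\varepsilon/\beta}\le c'E^{-2}\exp(-\kappa'E^{-1/2}).
\]
It remains to raise both sides to the power $1/\varepsilon=\fh'/E$.
\end{proof}

\subsection{Lower bound}

Fix $\delta\in\,]0,\frac12[$ and $\kappa'\coloneqq(1+\delta)\kappa$, and put
\[
 q\coloneqq\exp\big(-(1-\delta)^{-3}\kappa'\fh\,E^{-3/2}\big).
\]
We shall show that $I(z)$ cannot be typically of size $q$. So we assume that, for
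some $\eta\in\,]0,2q]$,
\begin{equation}\label{eq:hyp}
 \P\big(q/\Omega\le I(z)\le2q\Omega\big)\ge1-2E^2 .
\end{equation}
The next three lemmas refer to this value of $z$. A vertex $v$ is \emph{tame} if
$\T_v$ is infinite and
\[
 |y_v-\cC_v+zY_v|\le|z|^{3/2},\quad\Re y_v\ge0,\quad|1+y_v|^2\le\Omega,\quad
 q/\Omega\le I_v\le2q\Omega .
\]
By \eqref{eq:hyp} and Lemma~\ref{lem:regular}(i), the root is tame with
$\P$-probability $1-O(E^2)$. A tame vertex satisfies
$q/\Omega^2\le|\Im f(y_v)|\le2q\Omega$.

\begin{lem}\label{lem:hit}
Assume \eqref{eq:hyp} and fix $L\ge1$. For small $E$, all $\theta\in[-L,L]$ and
all $r\in[q^{1-\delta},1]$,
\[
 \P^*\big(|y-\theta|\le r,\ I\ge q/\Omega^2\big)\ge r\exp(-\kappa'E^{-1/2}).
\]
\end{lem}

\begin{proof}
Let $\mathcal K\subset\,]0,\infty[$ be compact. We claim that, for
$t\in\mathcal K$ and $r\in[q^{1-\delta}/2,1]$,
\begin{equation}\label{eq:fine}
 \sum_{k=2}^{k_0}\P^{\otimes k}\Big(\text{all $k$ roots are tame},\
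 \Big|\sum_{j=1}^k\Re f(y_j)-t\Big|\le r\Big)\ge cr .
\end{equation}
It suffices to treat small $r$. Let $\alpha$ be the density, on the event that the
root is tame, of $\Re f(y)$ plus an independent uniform variable on
$[-r/k_0,r/k_0]$. Since $q\Omega/r\to0$, it is within $o(1)$ in norm of the
convolution of $\alpha_z$ with that uniform law. By Lemma~\ref{lem:TV}, $\alpha$
satisfies the hypothesis of Lemma~\ref{lem:ac}. The $k$th term in \eqref{eq:fine}
is at least $(2r/k_0)\,\alpha^{*k}(t)$, so the claim follows.

We now build the tree in three steps. Apart from the trap, each step prescribes
the children of a bounded number of vertices, and this costs a constant factor.

Let $y_*\coloneqq-1/(4+(L+2)^{-1})$, so that the fourth iterate of $f$ maps $y_*$
to $-L-2$. Take a vertex with one trap child, from Lemma~\ref{lem:trap} with a
constant in $]\kappa,\kappa'[$, and with at most $k_0$ tame children. On the trap
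$|\frac{\d f}{\d y}|\le4$, so \eqref{eq:rec} shows that passing from $E$ to $z$
changes its value by at most $\exp(c'E^{-1/2})\,q$. Because $y_*>-\frac14$,
\eqref{eq:fine} puts the value of our vertex into any prescribed neighbourhood of
$y_*$ with conditional probability at least $c$.

Next add a path of three vertices above it. If the neighbourhood is small enough,
the top vertex $w$ satisfies $|f(y_w)+L+2|\le1$ and
$|\Im f(y_w)|\le\exp(c'E^{-1/2})\,q$.

Finally, let the root have the child $w$ and at most $k_0$ tame children. Apply
\eqref{eq:fine} with $t=\theta+E-\Re f(y_w)\in[1,2L+4]$ and with $r/2$. Then
$|\Re y-\theta|\le r/2$ and $q/\Omega^2\le I\le q^{1-\delta}/2$.
\end{proof}

Put $u(x)\coloneqq\prod_{k=1}^{|x|}(1+y_{x_k})^{-1}$. Given $L_0$, we call $x$
\emph{good} if $x$ and all its ancestors are tame, $\cC_x\le L_0$ and
$|u(x)|\ge q^{1-\delta}$.

\begin{lem}\label{lem:many}
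Assume \eqref{eq:hyp}. There are a constant $L_0$ and $n=O(E^{-3/2})$ such that
\[
 \E^*\sum_{|x|=n,\ x\text{ good}}|u(x)|
 \ge c\exp\Big(\frac{\kappa'E^{-1/2}}{1-\delta}\Big).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:ray} and Birkhoff's theorem, the averages of
$\ln(1+\cC_{x_k})$ and of $Y_{x_k}/(1+\cC_{x_k})$ along the ray converge
$\Q$-almost surely to finite positive limits $h_1$ and $h_2$. By \eqref{eq:id1}
and \eqref{eq:id2}, $h_1$ and $\fh h_2$ have the same mean. So $h_1\le\fh h_2$
with positive probability. Consequently there is a constant $h_*>0$ such that
$h_1<h_*$ and $\fh h_2>(1-\delta)h_*$ hold together with positive probability.

Let $n\coloneqq\lfloor(1-\delta)h_*^{-1}\ln(1/q)\rfloor$. For large $L_0$ and
small $E$, the following holds with $\Q$-probability at least $c$:
\[
 u^0(x_n)\ge q^{1-\delta},\qquad
 \sum_{k=1}^n\frac{Y_{x_k}}{1+\cC_{x_k}}\ge\frac{(1-\delta)h_*n}{\fh},\qquad
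 \cC_{x_n}\le L_0,
\]
and $x_0,\dots,x_n$ are tame. For the last requirement we used stationarity and
$nE^2\to0$. A tame vertex satisfies
$\ln|1+y_v|\le\ln(1+\cC_v)-EY_v/(1+\cC_v)+O(E^{3/2})$. Hence, on this event,
\[
 |u(x_n)|\ge c\,u^0(x_n)\exp\big((1-\delta)^2E\ln(1/q)/\fh\big)
 =c\,u^0(x_n)\exp\Big(\frac{\kappa'E^{-1/2}}{1-\delta}\Big).
\]
In particular $x_n$ is good. The claim follows from the definition of $\Q$,
because $\Phi(\cC)\,\cC_{x_n}\le L_0$.
\end{proof}

The last lemma is a quantitative form of the resonance mechanism of \cite{AW13}.
Instead of a second-moment estimate, it uses only that the shares of different
vertices in $I_o$ add up to at most one.

\begin{lem}\label{lem:few}
Assume \eqref{eq:hyp}. For $L_0$ and $n$ as in Lemma~\ref{lem:many},
\[
 \E^*\sum_{|x|=n,\ x\text{ good}}|u(x)|
 \le c'n^3\Omega^3\exp(\kappa'E^{-1/2}).
\]
\end{lem}

\begin{proof}
Let $S_x\coloneqq|u(x)|^2I_x/I_o$. By \eqref{eq:rec}, $\sum_{|x|=n}S_x\le1$. Fix a
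good vertex $x$ with $|x|=n$ and write $u_k\coloneqq u(x_k)$. Then $|u_k|$ is
non-increasing in $k$. We replace $\T_x$ by an independent tree with values $y'$
and $I'$, and denote the new value of $S_x$ by $\tilde S_x$.

The quantities $V_k\coloneqq y_{x_k}-f(y_{x_{k+1}})$, $k<n$, are not affected, and
$0\le-\Im V_k\le2q\Omega$. The sequence $(u_k)$ solves
$u_{k-1}=(2+V_k)u_k-u_{k+1}$. Let $(\tilde u_k)$ be the solution with
$\tilde u_n=1$ and $\tilde u_{n-1}=1+y'$. Up to normalisation, it is the function
$u$ of the new tree. So \eqref{eq:rec} gives
\begin{equation}\label{eq:share}
 \tilde S_x=\frac{I'}{I'+\sum_{k<n}|\tilde u_k|^2\,|\Im V_k|}.
\end{equation}
Put $\Sigma_k\coloneqq\sum_{j=k}^{n-1}u_n^2/(u_ju_{j+1})$ and
$\theta\coloneqq y_x-1/\Sigma_0$. Reduction of order gives
\[
 \tilde u_k=\frac{u_k}{u_n}\big(1+(y'-y_x)\Sigma_k\big)
 =\frac{u_k}{u_n}\Big(\frac{\Sigma_0-\Sigma_k}{\Sigma_0}+(y'-\theta)\Sigma_k\Big).
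\]
Each term of $\Sigma_0$ has modulus at most one and argument in $[0,4nq\Omega]$,
and the last term is $1/(1+y_x)$. Therefore $|\Sigma_0|\ge c$, $|\theta|\le L$ for
a constant $L$, and $|\Im\theta|\le c'nq\Omega\le|u_n|$. Moreover,
$|\Sigma_0-\Sigma_k|\le n|u_n/u_k|^2$ and $|\Sigma_k|\le n$.

Suppose that $|y'-\Re\theta|\le|u_n|$ and $I'\ge q/\Omega^2$. Then
$|\tilde u_k|\le c'n$ for all $k$, and \eqref{eq:share} gives
$\tilde S_x\ge c\,n^{-3}\Omega^{-3}$. By Lemma~\ref{lem:hit}, this happens with
conditional probability at least $|u(x)|\exp(-\kappa'E^{-1/2})$.

Given $x\in\T$, replacing $\T_x$ by an independent copy preserves $\P^*$. Summing
over all possible labels $x$ of length $n$, we conclude that
\[
 1\ge\sum_x\E^*[\tilde S_x;\,x\in\T]
 \ge c\,n^{-3}\Omega^{-3}\exp(-\kappa'E^{-1/2})\,
 \E^*\sum_{x\text{ good}}|u(x)| .\qedhere
\]
\end{proof}

We can now assemble the two bounds.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
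At $\eta=0$ we have $\pi\varrho_\T(E)=I/|y|^2$. By Lemma~\ref{lem:regular}(i),
$E\le|y|\le1/E$ outside an event of probability $O(E^m)$. Off this event,
$\varrho_\T(E)$, $I$ and $X$ differ only by factors polynomial in $E$. The upper
bound in \eqref{eq:main} thus follows from Lemma~\ref{lem:upper} and Markov's
inequality, since $\kappa'\fh'$ may be taken arbitrarily close to $\kappa\fh$.

For the lower bound, note that Lemmas~\ref{lem:many} and~\ref{lem:few} contradict
each other for small $E$. So \eqref{eq:hyp} fails for every $\eta\in\,]0,2q]$.
Let $\chi\colon[0,\infty[\,\to[0,1]$ be continuous, with $\chi=0$ on $[0,1]$ and
$\chi=1$ on $[2,\infty[$. The function
$\eta\mapsto\E[\chi(I(E+i\eta)/q)]$ is continuous on $[0,2q]$. It equals $1$ at
$\eta=2q$, because $I\ge\eta$.

Suppose that it takes the value $\frac12$ at some $\eta>0$. Then
$\P(I\ge q)\ge\frac12$ and $\P(I\ge2q)\le\frac12$. Applying Lemma~\ref{lem:conc}
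with $m=2$ to $s=q$ and to $s=2q\Omega$, we obtain \eqref{eq:hyp}, which is
impossible. Hence the function is at least $\frac12$ at $\eta=0$. Once more by
Lemma~\ref{lem:conc}, $\P(I(E+i0)\ge q/\Omega)\ge1-E^m$. As $\delta$ in the
definition of $q$ is arbitrary, \eqref{eq:main} follows.

By \eqref{eq:main} and Fubini's theorem, the set of $E\le2^{-j}$ which violate
\eqref{eq:as} has expected measure $O(2^{-jm})$ for every $m$. Markov's
inequality and the Borel--Cantelli lemma give the almost-sure statement.
\end{proof}

\section{Proof of Theorem \ref{thm:annealed}}\label{sec:annealed}

The upper bound is contained in Lemma~\ref{lem:regular}(iii). For the lower bound
let $\eta=0$, $a=f(y)$ and
\[
 \alpha(t)\coloneqq\frac1\pi\,\E\Big[\Im\frac1{a-t};\,I>0\Big].
\]
By Theorem~\ref{thm:main}, this density accounts for all but mass $o(1)$ of the
smoothed law $\alpha_E$. By Lemma~\ref{lem:TV}, it satisfies the hypothesis of
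Lemma~\ref{lem:ac} with $\mathcal K=[\frac13,2]$.

We restrict the expectation to trees whose root has one trap child $w$ and $k$
further children with $I>0$, where $2\le k\le k_0$. Given $\T_w$, the recursion
\eqref{eq:rec} and the semigroup property of the Poisson kernel show that the
average of $\pi^{-1}\Im(1/y)$ over the other subtrees is at least
$c\,\alpha^{*k}(E-f(y_w))$. Here $E-f(y_w)\in\mathcal K$. Summing over $k$ and
using Lemmas~\ref{lem:ac} and~\ref{lem:trap}, we obtain
$\E[\varrho_\T(E)]\ge c\exp(-\kappa'E^{-1/2})$ for every $\kappa'>\kappa$. \qed

\end{document}
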